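\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Pf}{\mathop{\rm Pf}\nolimits}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Logarithmic laws for the Lorentz mirror model\\ from a Pfaffian state sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We consider the Lorentz mirror model on the square lattice along its integrable
line, which contains the isotropic model with a fraction $1/9$ of empty sites.
A Pfaffian~\cite{DZ,KZ} plays here the part that the Izergin-Korepin determinant at
$\eta=2\pi/3$~\cite{Str} plays when no site is empty.
We prove that one ratio of these Pfaffians, formula (\ref{rho}), gives both the
density of the infinite trajectory on a cylinder of odd circumference $L$ and the
mean square winding number on a cylinder of even circumference.
The first decays as $\pi^2/(2\log L)$ and the second grows as $\frac14\log L$.
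As an application we obtain formula (\ref{Result}): in the plane, a light ray leaves
a box of size $n$ with probability at least $(\pi^2/2-o(1))/\log n$.
The earlier bound was $1/(2n+1)$~\cite{KS}.
\end{abstract}

\newpage

\begin{center}{\bf 1. Mirror model and its Pfaffian state sum}
\end{center}

Let each vertex of the square lattice be, independently of the others, in one of the
three states of figure 1. State $A$ joins the west edge to the north one and the south
edge to the east one. State $B$ joins west to south and north to east.
State $C$ joins west to east and south to north.
Thus $A$ and $B$ are two-sided mirrors and $C$ is an empty site.
The edges are divided into {\it trajectories}, the paths of a light ray.
A trajectory is either closed or infinite in both directions.

\begin{center}
\begin{picture}(270,75)
\multiput(0,47)(100,0){3}{\line(1,0){50}}
\multiput(25,22)(100,0){3}{\line(0,1){50}}
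\thicklines
\put(13,35){\line(1,1){24}}
\put(113,59){\line(1,-1){24}}
\put(56,43){$A$}
\put(156,43){$B$}
\put(256,43){$C$}
\put(104,0){Figure 1}
\end{picture}
\end{center}

The probabilities of the three states are
\begin{equation}
\label{weights}
a(u)=\frac{2(1-u)}{N(u)},\quad b(u)=\frac{2u}{N(u)},\quad c(u)=\frac{u(1-u)}{N(u)},
\end{equation}
where $N(u)=(1+u)(2-u)$ and $0<u<1$. These are the weights for which Martins, Nienhuis and
Rietman~\cite{MNR} found the model to be integrable.
The isotropic point $u=1/2$ has $a=b=4/9$ and $c=1/9$.

The mirror model was introduced by Ruijgrok and Cohen~\cite{RC}; see also Section 13.3 of
the book~\cite{Gr}. For $a=b=1/2$ its trajectories are the hulls of critical bond
percolation, and the probability to travel a distance $n$ decays as a power of $n$.
With empty sites the trajectories cross, and a different behaviour is expected.
Simulations~\cite{ZKC,OP} and field theory~\cite{JRS,NSSO} predict logarithmic laws,
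in particular a decay of order $1/\log n$.
The best rigorous lower bound known to us is $1/(2n+1)$. Kozma and
Sidoravicius~\cite{KS} obtained it, for any density of mirrors, from the fact that a
cylinder of odd circumference carries an infinite trajectory.

Without empty sites the model on a cylinder is tied to alternating sign matrices.
The components of its ground state add up to the Izergin-Korepin determinant at
$\eta=2\pi/3$~\cite{DZ0}. Stroganov~\cite{Str} showed that this determinant and its
half-turn symmetric companion form a closed recurrence system.
Mitra and Nienhuis~\cite{MN} conjectured that the corresponding numbers of matrices
also give the density of the infinite trajectory.
For the weights (\ref{weights}), de Gier and Nienhuis~\cite{GN} observed that the ground
state again consists of integers. Their sum is~\cite{DZ,KZ}
\begin{equation}
\label{Zhom}
Z_{2n}=\det_{0\le i,j<n}\binom{2i+2j+1}{2i},\qquad
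Z_{2n+1}=\det_{0\le i,j<n}\binom{2i+2j+3}{2i+1},
\end{equation}
so that $Z_0,Z_1,\dots=1,1,1,3,7,55,307,6153,\dots$ Put
\begin{equation}
\label{rho}
\rho_L=\frac{Z_{L+1}Z_{L-1}}{Z_L^2}=1,\ 3,\ \frac79,\ \frac{165}{49},\
\frac{2149}{3025},\ \dots\qquad (L=1,2,\dots).
\end{equation}
In this paper we prove the following statement. The cylinder of circumference $L$ is the
lattice $({\mathbb Z}/L{\mathbb Z})\times{\mathbb Z}$, with vertical axis.

\medskip
\noindent{\bf Theorem.} {\it Let $0<u<1$.

\noindent{\rm (i)} On a cylinder of odd circumference $L$ almost surely exactly one trajectory
is infinite. A given vertical edge lies on it with probability $\rho_L$.

\noindent{\rm (ii)} On a cylinder of even circumference $L$ almost surely all trajectories are closed.
The winding number $w$ of the trajectory through a given vertical edge satisfies
${\mathbb E}\,w^2=\rho_L/2$.

\noindent{\rm (iii)} As $L\to\infty$,
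\[
\rho_L=\frac{\pi^2}{2\log L+O(\log\log L)}\quad(L\mbox{ odd}),\qquad
\rho_L=\frac12\log L+O(\log\log L)\quad(L\mbox{ even}).
\]
{\rm (iv)} In the plane, a ray sent from the origin leaves the box $[-n,n]^2$ with
probability at least $\rho_{2n+1}\sim\pi^2/(2\log n)$.}
\medskip

We need the inhomogeneous model. Attach a spectral parameter $z_j$ to the $j$th column
of the cylinder and use the weights (\ref{weights}) with $u=t-z_j$ in this column.
The parameters are called {\it admissible} if $0<t-z_j<1$ for all $j$.
A {\it pattern} is a pairing of the points $1,\dots,L$, with crossings allowed
and with one point left unpaired if $L$ is odd.
Adding a row on top of a pattern and erasing closed loops defines the transfer matrix
$T_L(t;z)$ on linear combinations of patterns.
It is rational in $t,z$ and preserves the sum of components.

Call the row $ABAB\dots$ {\it blocking}. It lets no strand through if $L$ is even and
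exactly one if $L$ is odd, so it sends all patterns to the same one.
For admissible parameters, blocking rows occur almost surely infinitely often in both directions.
This proves the first sentences of (i) and (ii).
It also shows that the eigenvalue $1$ of $T_L$ is simple and that all other eigenvalues
have smaller modulus. Let $p(z)$ be the fixed vector with sum of components $1$.
It is the law of the pattern which the lower half of the cylinder induces on a horizontal cut.

Let $e_i$ be the operator which joins the strands ending at $i$ and $i+1$ and creates
a new pair $(i,i+1)$. Let $f_i$ cross these two strands, and put
\[
R_i(u)=a(u)+b(u)e_i+c(u)f_i .
\]
One checks that $R_i(-u)R_i(u)=1$ and $R_i(1)=e_i$. For even $L$ define
\begin{equation}
\label{Zdef}
Z_L(z)=\prod_{1\le i<j\le L}\frac{1-(z_j-z_i)^2}{z_j-z_i}\;
\Pf\left[\frac{z_j-z_i}{1-(z_j-z_i)^2}\right]_{i,j=1}^L .
\end{equation}
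We use one earlier result. It was found by Di Francesco and Zinn-Justin~\cite{DZ},
and its proof was completed by Knutson and Zinn-Justin~\cite{KZ}.

\medskip
\noindent{\bf Sum rule.} {\it For even $L$ the vector $\Psi(z)=Z_L(z)p(z)$ does not depend on
$t$, its components are polynomials in $z$, and
\begin{equation}
\label{exchange}
\Psi(s_iz)=R_i(z_i-z_{i+1})\Psi(z),\qquad 1\le i<L,
\end{equation}
where $s_i$ interchanges $z_i$ and $z_{i+1}$.}

\begin{center}{\bf 2. Companion of odd order and a transparent column}
\end{center}

For $L=2n+1$ define $Z_L(z)$ as $(-1)^n$ times the right-hand side of (\ref{Zdef}),
where the skew-symmetric matrix is bordered by a last column of $1$'s and a last row of $-1$'s.
For both parities $Z_L(z)$ is a symmetric polynomial. It is invariant under a common shift of
the variables and under $z\to-z$. Expansion of the Pfaffian gives
\begin{eqnarray}
\label{Zinf}
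&&Z_L(z_1,\dots,z_{L-1},x)=(-x^2)^{\lfloor (L-1)/2\rfloor}Z_{L-1}(z_1,\dots,z_{L-1})
+\mbox{lower powers of }x,\qquad\\
\label{Zrec}
&&Z_L(z_1,\dots,z_{L-2},x,x+1)=Z_{L-2}(z_1,\dots,z_{L-2})\prod_{k=1}^{L-2}N(z_k-x).
\end{eqnarray}
The coefficient of $x^iy^j$ in $(y-x)/(1-(y-x)^2)$ is $(-1)^i\binom{i+j}{i}$ for odd $i+j$
and zero otherwise. As $z\to0$ the Pfaffian divided by the Vandermonde product tends to
the Pfaffian of these coefficients, $0\le i,j<L$. For odd $L$ the border becomes
$(1,0,\dots,0)$ and removes the index $0$. Hence $Z_L(0)$ is the number (\ref{Zhom}).

Now let $z_L=x$ tend to infinity while $t,z_1,\dots,z_{L-1}$ stay admissible.
With $\eps=1/(t-x)$, a vertex of the last column is the formal combination
\begin{equation}
\label{probe}
aA+bB+cC=C+2\eps(A-B)-2\eps^2(B-C)+O(\eps^3).
\end{equation}
At $\eps=0$ this column is transparent, and a blocking row in the other $L-1$ columns again
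sends all patterns to the same one. So the eigenvalue $1$ is simple and dominant at $\eps=0$,
and therefore for all small complex $\eps$. For any pattern $\pi$ the vectors $T_L^H\pi$
converge to the normalized fixed vector as $H\to\infty$, uniformly in small $\eps$, and this
vector is analytic in $\eps$.

Take first $L=2n+2$. Identify a pattern with the pattern on $2n+1$ points in which the partner
of $L$ is unpaired. At $\eps=0$ this turns $T_L$ into $T_{L-1}$. By (\ref{Zinf}), the vector
$(-x^2)^{-n}\Psi(z_1,\dots,z_{L-1},x)$ then tends to $Z_{L-1}\,p(z_1,\dots,z_{L-1})$.
The limit is a coefficient of a polynomial vector.
Thus {\it the sum rule and equation (\ref{exchange}) hold for odd $L$ as well}
(this case is also treated in~\cite{KZ}).

From now on $L$ is odd. Since $p(z)$ does not depend on $t$, it is invariant under a common
shift of the $z_j$. Reflection in a horizontal line interchanges $A$ and $B$, that is,
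replaces $u$ by $1-u$. So the pattern induced by the upper half of the cylinder has the law $p(-z)$.
Two patterns glued along the cut form one open path and some closed loops.
Put $\chi(\pi',\pi)=1$ if the point $1$ lies on the open path and $\chi(\pi',\pi)=0$ otherwise,
and extend $\chi$ bilinearly. The rational function
\begin{equation}
\label{Wdef}
W_L(z)=\chi\bigl(p(-z),p(z)\bigr)
\end{equation}
is, for admissible parameters, the probability that a marked vertical edge of the first column
lies on the infinite trajectory. The product $Z_L(z)^2W_L(z)$ is a polynomial.

\medskip
\noindent{\bf Lemma.} {\it Let $L\ge3$ be odd and let $t,z_1,\dots,z_{L-1}$ be admissible. Then
\begin{equation}
\label{Winf}
W_L(z_1,\dots,z_{L-1},x)=-\frac{2\,{\mathbb E}\,w^2}{x^2}+O(x^{-3}),\qquad x\to\infty,
\end{equation}
where $w$ is the winding number of the trajectory through the marked edge on the even
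cylinder with parameters $z_1,\dots,z_{L-1}$.}
\medskip

\noindent{\it Proof.} Keep $H$ rows on each side of the cut and close both ends by a fixed
pattern in which $L$ is unpaired. Let $W^{(H)}(\eps)$ be the total weight of the configurations
in which the marked edge lies on the open path. It converges to $W_L$ uniformly in small $\eps$,
so the Taylor coefficients converge as well.

Fix the states in the first $L-1$ columns and expand the last column by (\ref{probe}).
If all its vertices are $C$, the open path is the last column itself and the marked edge lies
on a closed loop $\gamma$. Orient $\gamma$. Put $\sigma_r=1$ or $-1$ if $\gamma$ crosses the last
column in row $r$ eastwards or westwards, and $\sigma_r=0$ if it does not cross there.

One mirror, of either kind, in row $r$ merges the loop crossing there with the open path.
So the terms of order $1$ and $\eps$ vanish, and the terms with one factor $B-C$ give
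$-2\eps^2\sum_r\sigma_r^2$.

It remains to insert $A-B$ in two rows $r<r'$. If $\sigma_r\sigma_{r'}=0$, the outcome for
the marked edge is the same for all four choices of mirrors, and their signed sum is zero.
Otherwise the two crossings cut $\gamma$ into two arcs.
The open path comes from below and turns into one of them in row $r$. In row $r'$ it either
leaves upwards, or goes down to row $r$ and runs through the other arc too.
Exactly one of the four choices misses the marked edge: the path takes the arc not containing
it and then leaves upwards.
Let $d,d'=\pm1$ be the directions, east being positive, in which this arc starts from
row $r$ and arrives in row $r'$. The required mirrors have the signs $d$ and $d'$ in $A-B$, and
$dd'=\sigma_r\sigma_{r'}$. The four signs add up to zero, so the other three choices contribute
$-4\eps^2\sigma_r\sigma_{r'}$. Altogether
\[
W^{(H)}(\eps)=-2\eps^2\,{\mathbb E}\Bigl(\sum_r\sigma_r\Bigr)^2+O(\eps^3).
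\]
The sum equals $w$ as soon as both groups of $H$ rows contain a blocking row.
Its modulus never exceeds the number of rows from the nearest blocking row below the cut to
the nearest one above, and this number has an exponential tail. Letting $H\to\infty$ gives
(\ref{Winf}). \hfill$\square$

\begin{center}{\bf 3. The main identity}
\end{center}

We first look at $L=3$. At $z=0$ the three patterns are equally likely.
The point $1$ is off the open path only when the upper and lower patterns coincide and their
unpaired point is $2$ or $3$. So $W_3(0)=7/9=Z_4Z_2/Z_3^2$.
For $L=5$ the fifteen patterns have weights $1,3,7$, five of each, and direct summation gives
$W_5(0)=2149/3025=Z_6Z_4/Z_5^2$.
The general identity is obtained by doubling the parameter of the marked column in one
factor and deleting it in the other:
\begin{equation}
\label{main}
W_L(z)=\frac{Z_{L+1}(z_1,z_1,z_2,\dots,z_L)\;Z_{L-1}(z_2,\dots,z_L)}{Z_L(z_1,\dots,z_L)^2},
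\qquad L\mbox{ odd}.
\end{equation}
We prove it by symmetry, recurrence and a count of degrees, as is customary for the
Izergin-Korepin determinant. Ikhlef and Ponsaing~\cite{IP} applied this method to a pair of
ground states of the model without crossings, for a boundary edge of a strip; see also~\cite{Zh}.
Here the degree is controlled by the Lemma.

For $2\le i<L$, a diagram $e_i$ or $f_i$ placed between two patterns does not touch
the point $1$ and may be attached to either pattern. Therefore
\begin{equation}
\label{adjoint}
\chi(e_iv',v)=\chi(v',e_iv),\qquad \chi(f_iv',v)=\chi(v',f_iv).
\end{equation}
Together with (\ref{exchange}) and $R_i(-u)R_i(u)=1$, this shows that $W_L$ is symmetric in
$z_2,\dots,z_L$.

Next let $z_{i+1}=z_i+1$. By (\ref{Zrec}), $Z_L$ does not vanish identically on this hyperplane.
Write $\hat z$ for $z$ without $z_i,z_{i+1}$, and let $\varphi_i$ insert a pair $(i,i+1)$
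into a pattern on $L-2$ points. We have
\begin{equation}
\label{Tphi}
T_L(t;z)\,\varphi_i=\varphi_i\,T_{L-2}(t;\hat z).
\end{equation}
Indeed, join from below two neighbouring vertices with arguments $u$ and $u-1$.
Of the three pairings of their four free edges, two have the weights
\[
b(u)c(u-1)+c(u)a(u-1)=0,\qquad a(u)+(1-a(u))\,b(u-1)=0.
\]
The third joins west to east and the two upper edges to each other, and so has weight $1$.

By (\ref{exchange}), $p(z)=e_i\,p(s_iz)$ lies in the image of $\varphi_i$.
By (\ref{Tphi}) its preimage is fixed by $T_{L-2}(t;\hat z)$, whose fixed vector is
generically unique. Also $e_i\,p(-z)=p(-s_iz)$, and $-s_iz$ lies on the same hyperplane. Hence
\begin{equation}
\label{prec}
p(z)=\varphi_i\,p(\hat z),\qquad e_i\,p(-z)=\varphi_i\,p(-\hat z).
\end{equation}
For $i\ge2$ we use $\varphi_i=e_i\varphi_i$ and (\ref{adjoint}) to obtain
\begin{equation}
\label{Wrec}
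W_L(z)=\chi\bigl(\varphi_i\,p(-\hat z),\varphi_i\,p(\hat z)\bigr)=W_{L-2}(\hat z).
\end{equation}
For $i=1$, equation (\ref{prec}) says that the points $1$ and $2$ are paired from below,
so they lie on the open path together. Rotating the cylinder and using the symmetry, we get
\begin{equation}
\label{Wswap}
W_L(x,x+1,z_3,\dots,z_L)=W_L(x+1,x,z_3,\dots,z_L).
\end{equation}

Identity (\ref{main}) is trivial for $L=1$. Let $L\ge3$ and assume it for $L-2$.
Denote by $D(z)$ the difference of its two sides multiplied by $Z_L(z)^2$.
This is a polynomial, symmetric in $z_2,\dots,z_L$ and invariant under a common shift.

By (\ref{Zrec}) the right-hand side of (\ref{main}) satisfies the recurrence (\ref{Wrec}).
So $D$ vanishes when $z_j=z_i+1$ with $i,j\ge2$, and it is divisible by
\[
\Pi=\prod_{2\le i<j\le L}\bigl(1-(z_i-z_j)^2\bigr).
\]
By (\ref{Zinf}) and the Lemma, the polynomial $Z_L^2W_L$ has degree at most $2(L-1)-2$
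in $z_L$. The numerator in (\ref{main}) has degree $(L-1)+(L-3)$.
Both numbers equal $2L-4$, the degree of $\Pi$ in $z_L$.
So $D/\Pi$ does not depend on $z_2,\dots,z_L$, and by shift invariance it is a constant.

Finally, the right-hand side of (\ref{main}) satisfies (\ref{Wswap}). To see this write
$z'=(z_3,\dots,z_L)$. By (\ref{Zrec}) and $N(0)=N(1)=2$, its numerator at both points equals
\[
2\,Z_{L-1}(x,z')\,Z_{L-1}(x+1,z')\prod_{k=3}^LN(z_k-x).
\]
Thus $D(x,x+1,z')=D(x+1,x,z')$. The product $\Pi$ does not have this property,
so the constant is zero. Identity (\ref{main}) is proved.

Putting $z=0$ and $t=u$ gives part (i) of the Theorem. Now put $z_1=\dots=z_{L-1}=0$ and
let $z_L=x\to\infty$. By (\ref{Zinf}), the right-hand side of (\ref{main}) is
$-\rho_{L-1}/x^2+O(x^{-3})$. Comparison with (\ref{Winf}) gives part (ii).

\begin{center}{\bf 4. Application to large cylinders and to the plane}
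\end{center}

The probability measure $\mu(dk)=\frac12|k|e^{-|k|}dk$ on the real line has the even
moments $\int k^{2m}d\mu=(2m+1)!$. By (\ref{Zhom}), the numbers $\tau_L=Z_L\prod_{j<L}j!$ are
its Hankel determinants:
\[
\tau_{2n}=\det_{0\le i,j<n}(2i+2j+1)!,\qquad \tau_{2n+1}=\det_{0\le i,j<n}(2i+2j+3)!\,.
\]
So the monic orthogonal polynomial of degree $m$ has the squared norm $h_m=\tau_{m+2}/\tau_m$.
The orthonormal polynomials satisfy
\begin{equation}
\label{three}
kP_m=\sqrt{\beta_{m+1}}\,P_{m+1}+\sqrt{\beta_m}\,P_{m-1},\qquad
\beta_m=\frac{h_m}{h_{m-1}}=m(m+1)\rho_m\rho_{m+1}.
\end{equation}
The last relation ties the odd and even cylinders together. Put $y_n=P_{2n}(0)^2$.
Then $y_0=1$ and $y_{n+1}/y_n=\beta_{2n+1}/\beta_{2n+2}$, whence
\begin{equation}
\label{rhoy}
\rho_{2n+1}=\frac1{(2n+1)y_n},\qquad \rho_{2n}=\frac{\beta_{2n}\,y_n}{2n}.
\end{equation}
We estimate first $\beta_m$ and then $y_n$. The signs $\lesssim$ and $\gtrsim$ denote
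inequalities up to absolute constants.

We have $d\mu=(1-e^{-2|k|})\,d\mu_0$, where $d\mu_0=k\,dk/(4\sinh k)$ is a Meixner-Pollaczek
weight. Its orthogonal polynomials are given by
\[
\sum_{m\ge0}Q_m(k)\zeta^m=\frac{\exp\bigl(\frac{2k}{\pi}\arctan\zeta\bigr)}{1+\zeta^2},
\qquad \int Q_mQ_j\,d\mu_0=\frac{\pi^2}{8}(m+1)\delta_{mj}.
\]
The orthogonality follows from $\int e^{vk}d\mu_0=\pi^2/(8\cos^2(\pi v/2))$.
The leading coefficient of $Q_m$ is $(2/\pi)^m/m!$, so the monic squared norms satisfy
$h^0_m/h^0_{m-1}=\pi^2m(m+1)/4$.
In the unit disc $|\mathop{\rm Re}\arctan\zeta|\le\pi/4$. Cauchy's formula on the circle
$|\zeta|=1-1/(m+2)$ therefore gives, for the orthonormal polynomials $q_m$ and real $k$,
\begin{equation}
\label{qbound}
q_m(k)^2\lesssim e^{|k|}\,\frac{\log^2(m+2)}{m+1}.
\end{equation}

Write $\|f\|^2=\int f^2d\mu_0$ and $\|f\|_*^2=\int f^2e^{-2|k|}d\mu_0$, and let $m\ge2$.
By (\ref{qbound}), $\|q_m\|_*^2\lesssim m^{-1}\log^2m$.
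If $g$ is a polynomial of degree less than $m$, then for $|k|\le1$
\[
g(k)^2\le\|g\|^2\sum_{j<m}q_j(k)^2\lesssim\|g\|^2\log^3m .
\]
So an interval around $0$ of length $\gtrsim\log^{-3}m$ carries at most half of $\|g\|^2$.
Consequently $\|g\|_*^2\le(1-\delta)\|g\|^2$ with $\delta\gtrsim\log^{-3}m$ independent of $g$, and
\[
\int(q_m+g)^2d\mu\ge1+\|g\|^2-(1+\delta)\|g\|_*^2-(1+\delta^{-1})\|q_m\|_*^2
\ge1-O\Bigl(\frac{\log^5m}{m}\Bigr).
\]
The minimum of the left-hand side over $g$ is $h_m/h_m^0$, and it is at most $1$. Hence
\begin{equation}
\label{beta}
\beta_m=\frac{\pi^2m^2}{4}\Bigl(1+O\Bigl(\frac{\log^5m}{m}\Bigr)\Bigr),\qquad
\frac{y_{j+1}}{y_j}=1+O\Bigl(\frac{\log^5j}{j}\Bigr).
\end{equation}

These estimates do not determine the size of $y_n$. It is fixed by an exact relation.
The polynomial $P_{2n}'(k)/k$ has degree less than $2n$, so
$\int_0^\infty P_{2n}P_{2n}'e^{-k}dk=0$. Integration by parts then gives
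\begin{equation}
\label{parts}
y_n=\int_0^\infty P_{2n}^2\,e^{-k}dk=\int\frac{P_{2n}^2}{|k|}\,d\mu
=\frac2\pi\int_0^\infty ds\int\frac{P_{2n}^2}{k^2+s^2}\,d\mu .
\end{equation}
Polynomials are dense in $L^2((k^2+s^2)\mu)$, since this measure has exponential moments.
By the Cauchy-Schwarz inequality the inner integral in (\ref{parts}) is thus the supremum of
\[
\Bigl(\int FP_{2n}\,d\mu\Bigr)^2\Big/\int F^2(k^2+s^2)\,d\mu
\]
over even polynomials $F$. Write $F=\sum_j\phi_jP_{2j}(0)P_{2j}$. By (\ref{three}),
\[
kF=\sum_j\sqrt{\beta_{2j+1}}\,P_{2j}(0)\,(\phi_j-\phi_{j+1})P_{2j+1}.
\]
So (\ref{parts}) takes the form
\begin{equation}
\label{string}
\int_0^\infty G_n(s)\,ds=\frac\pi2,\qquad G_n(s)=\sup_\phi\frac{\phi_n^2}{E_s(\phi)},
\end{equation}
where $\phi$ runs over nonzero finitely supported sequences and
\[
E_s(\phi)=\sum_{j\ge0}y_j\Bigl(\beta_{2j+1}(\phi_{j+1}-\phi_j)^2+s^2\phi_j^2\Bigr).
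\]
Let $n$ be large. We split the integral in (\ref{string}) at $s_0=\log^7n$.

{\it The range $s\ge s_0$.} Put $\ell=\lfloor n/\log^6n\rfloor$.
By (\ref{beta}), in the window $|j-n|\le\ell$ we have $y_j=y_n$ and $\beta_{2j+1}=\pi^2n^2$
up to factors $1+O(1/\log n)$.
For the homogeneous form $\sum_{j\in{\mathbb Z}}(\pi^2n^2(\phi_{j+1}-\phi_j)^2+s^2\phi_j^2)$
the supremum is
\[
\frac1{2\pi}\int_0^{2\pi}\frac{d\theta}{s^2+4\pi^2n^2\sin^2(\theta/2)}
=\frac1{s\sqrt{s^2+4\pi^2n^2}}.
\]
It is attained at $\phi_j=\lambda^{|j-n|}$, where $0<\lambda<1$ and
$\lambda+\lambda^{-1}-2=s^2/(\pi n)^2$.
By the method of images, restricting the homogeneous form to the window, with zero or with free
boundary values, changes this supremum by a factor $1+O(\lambda^\ell)$.
For $s\ge s_0$ the number $\lambda^\ell$ is at most a fixed negative power of $n$.
Zero boundary values bound $G_n$ from below, and dropping the terms outside the window
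bounds it from above. Therefore
\begin{equation}
\label{large}
\int_{s_0}^\infty G_n\,ds=\frac{1+O(1/\log n)}{y_n}\int_{s_0}^\infty
\frac{ds}{s\sqrt{s^2+4\pi^2n^2}}=\frac{\log n+O(\log\log n)}{2\pi n\,y_n}.
\end{equation}
In view of (\ref{string}) this already proves
\begin{equation}
\label{ylow}
y_j\gtrsim\frac{\log j}{j},\qquad j\ge2 .
\end{equation}

{\it The range $0<s\le s_0$.} Put $M=\lfloor ne^{1/s}\rfloor$, so that
$1/(2s)\le\log(M/n)\le1/s$. By (\ref{ylow}) and (\ref{beta}),
\[
s^2\sum_{j=n}^My_j\gtrsim1+s\log n,\qquad
\sum_{j=n}^{M-1}\frac1{y_j\beta_{2j+1}}\lesssim\sum_{j=n}^{M-1}\frac1{j\log j}
\lesssim\log\Bigl(1+\frac1{s\log n}\Bigr).
\]
By the first inequality, $\phi_i^2\lesssim E_s(\phi)/(1+s\log n)$ for some $i\in[n,M]$.
By the second one and the Cauchy-Schwarz inequality,
\[
(\phi_n-\phi_i)^2\lesssim E_s(\phi)\log\Bigl(1+\frac1{s\log n}\Bigr).
\]
Since $1/(1+v)\le\log(1+1/v)$ for $v>0$, we get $G_n(s)\lesssim\log(1+1/(s\log n))$, and
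\begin{equation}
\label{small}
\int_0^{s_0}G_n\,ds\lesssim\frac{1+\log(1+s_0\log n)}{\log n}\lesssim\frac{\log\log n}{\log n}.
\end{equation}

Equations (\ref{string}), (\ref{large}) and (\ref{small}) give
\[
y_n=\frac{\log n+O(\log\log n)}{\pi^2n}.
\]
With (\ref{rhoy}) and (\ref{beta}) this proves part (iii) of the Theorem.

It remains to pass to the plane, which we do as in~\cite{KS}.
Use the same states in the box $[-n,n]^2$ for the plane and for the cylinder of
circumference $2n+1$. Send a ray along a vertical edge at the origin.
If it never leaves the box, its trajectory is closed, and the same closed trajectory
is present on the cylinder. By part (i) this has probability at most $1-\rho_{2n+1}$.
Reflection in the main diagonal preserves the states $A$, $B$, $C$, so a horizontal edge gives
the same probability. Thus, for every $0<u<1$,
\begin{equation}
\label{Result}
{\mathbb P}\bigl(\mbox{the ray leaves }[-n,n]^2\bigr)\ \ge\
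\frac{Z_{2n+2}\,Z_{2n}}{Z_{2n+1}^2}\ =\ \frac{\pi^2}{2\log n+O(\log\log n)},
\end{equation}
which is part (iv).

In particular, along the whole line (\ref{weights}) the escape probability decays more slowly
than any power of $n$, unlike that of percolation hulls, and the logarithm of the length of a
trajectory has infinite mean. The lower bound (\ref{Result}) has the order predicted
in~\cite{NSSO}. We do not prove a matching upper bound in the plane, nor that all planar
trajectories are closed: a ray may leave the box and still belong to a closed trajectory of the
cylinder.

\end{document}
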